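# Eigenvectors of a large sample covariance matrix are Haar distributed to exponential precision

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S_n=\frac1nXX^T$, where $X$ is a $p\times n$ matrix with i.i.d. real standardized sub-Gaussian entries and $p/n\to y\in(0,1)$. In this paper, we prove that any fixed number of entire eigenvectors of $S_n$, taken anywhere in the spectrum, can be coupled with columns of a Haar orthogonal matrix so that the error is at most $e^{-cn}$ with probability tending to one. No smoothness or moment matching is assumed. For entries taking finitely many values the precision is best possible up to the value of $c$, since the eigenvectors then carry a positive fraction of all the entropy of $X$. The result follows from convergence to Haar measure in total variation after an exponentially small Gaussian perturbation of $X$. This proves, for any fixed number of columns, the conjecture that the eigenmatrix of $S_n$ is asymptotically Haar distributed.

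## 1. Introduction

Let $X=(x_{ij})$ be a $p\times n$ matrix of independent and identically distributed (i.i.d.) real random variables with mean $0$ and variance $1$. Its columns form a sample of size $n$, with sample covariance matrix
$$S_n=\frac1nXX^T .$$
We consider the regime $p/n\to y\in(0,1)$.

The eigenvalues of $S_n$ are well understood. Their empirical distribution tends to the law of Marčenko and Pastur (1967), and their linear statistics are asymptotically normal [Bai and Silverstein (2004)]. Each of them lies within $n^{o(1)}$ spacings of a deterministic location [see Bloemendal et al. (2014)].

For normal entries the eigenmatrix, that is, the matrix of orthonormal eigenvectors, is Haar distributed. A long-standing conjecture says that this remains asymptotically true for other entries, and part of the problem is to say in what sense. Silverstein (1981, 1990) proposed to test the eigenmatrix through the coordinates of one fixed vector in the eigenbasis. Bai, Miao and Pan (2007) developed this test, and Bai, Liu and Wong (2011) extended it to families of vectors.

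Later work treats individual eigenvectors. Finitely many of their projections are asymptotically normal. For Wigner matrices this is due to Tao and Vu (2012), Knowles and Yin (2013), Bourgade and Yau (2017) and Marcinek and Yau (2022); for principal components see Bloemendal et al. (2016). Benigni and Lopatto (2026) reach $n^{1/4-\epsilon}$ coordinates of one eigenvector of a Wigner matrix with smooth entries. They, Bao, Bucht and Schnelli (2026) and Osman (2026) also obtain Gumbel laws for the largest coordinate.

Each of these results concerns particular statistics. We shall compare the law of the entire eigenvectors with Haar measure. For discrete entries there is a limit to any such comparison. A sign matrix takes $2^{pn}$ values, while about $\delta^{-p}$ balls of radius $\delta$ are needed to cover most of the sphere. Hence an eigenvector cannot look uniform much below the scale $2^{-n}$. We prove that it does look uniform down to the scale $e^{-cn}$. The closest earlier result of this kind that we know is due to Sah, Sahasrabudhe and Sawhney (2024). They prove universality at exponentially small scales for one real statistic, the least singular value of a square matrix.

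Our approach has two parts. We first treat all test functions that are smooth on a polynomial scale, by Stein's method on the orthogonal group [cf. Meckes (2008)]. A pair $u,v$ of singular vectors is unchanged by perturbations $Y$ with $Yv=0$ and $Y^Tu=0$. This gives a linear differential equation for every function of $u$, which turns a weak bound on its expected derivatives into a nearly optimal one.

We then pass from polynomial to exponential scales. The Kac–Rice formula writes the density of $(u,v)$ as a density of $(Xv,X^Tu)$, weighted by a function of the spectrum. Osman (2026) uses a related formula for matrices with a polynomially small Gaussian component. We replace the weight by a polynomial of degree $O(n^{1.05})$, and show that such a polynomial detects high frequencies in only a few rows and columns. This allows us to insert noise of polynomial size at an exponentially small cost. The interplay of low degree and noise is familiar from the theory of pseudorandomness [Haramaty, Lee and Viola (2018)].

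## 2. Main results

Fix an integer $k\ge1$. Let $\mathbb S_p$ be the set of $p\times k$ matrices with orthonormal columns, and let $\mu$ be the law of $k$ columns of a Haar orthogonal matrix. Let $\sigma_1\ge\dots\ge\sigma_p$ be the singular values of $X$. Choose indices $i_1<\dots<i_k$, which may depend on $n$ in any way. Let $U(X)\in\mathbb S_p$ consist of unit eigenvectors of $S_n$ for the eigenvalues $\sigma_{i_a}^2/n$, multiplied by independent random signs. Ties are resolved by a fixed measurable rule.

We write $|\cdot|$ for the Euclidean or Frobenius norm. The matrix $Z$ is $p\times n$, is independent of $X$, and has i.i.d. standard normal entries.

**Theorem 1.** *Assume that the entries of $X$ are i.i.d. with mean $0$, variance $1$ and $\mathrm E\exp(x_{11}^2/K_0)\le2$, and that $p/n\to y\in(0,1)$. There is $c=c(k,y,K_0)>0$ such that, for all large $n$, all choices of the indices and all $\tau\ge e^{-cn}$,*
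$$\sup_A\big|\mathrm P\big(U(X+\sqrt\tau Z)\in A\big)-\mu(A)\big|\le n^{-c},$$
*where $A$ runs over the Borel subsets of $\mathbb S_p$.*

For the unperturbed matrix we obtain the following theorem.

**Theorem 2.** *Assume the conditions of Theorem 1.*

(a) *For some $c>0$ and all large $n$, there is a coupling of $U(X)$ with $U_*\sim\mu$ such that*
$$\mathrm P\big(|U(X)-U_*|>e^{-cn}\big)\le n^{-c}.$$

(b) *If $x_{11}$ is discrete with finite Shannon entropy $h_0$, and $r>h_0/k$, then $\mathrm P(|U(X)-U_*|\le e^{-rn})\to0$ for all couplings.*

**Remark 1.** Every bounded statistic of the $pk$ coordinates with Lipschitz constant $e^{o(n)}$ therefore has asymptotically its Haar expectation. For sign matrices, the best precision lies between $2^{-(1+o(1))n/k}$ and $e^{-cn}$. The condition $\mathrm Ex_{11}^4=3$ of Bai, Liu and Wong (2011), whose statistics involve all $p$ eigenvectors, is not needed here.

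Very little regularity suffices to remove the perturbation in Theorem 1.

**Corollary 1.** *Assume also that $x_{11}$ has a density $f$ with $\int|f(x+h)-f(x)|\,dx=o(\log^{-2}(1/|h|))$ as $h\to0$. Then the total variation distance between the law of $U(X)$ and $\mu$ tends to zero.*

**Remark 2.** We do not determine the best constant in Theorem 2(a). Nor do we treat growing $k$, complex entries or $y\ge1$.

## 3. The proof of Theorem 1

We first fix notation. Put $\varepsilon=10^{-5}$. The constants $c,C$ may change from line to line. A quantity is *negligible* if it is $O(n^{-D})$ for every $D$. We write $\|\cdot\|$ for the operator norm, $|\cdot|_1$ for the entrywise $\ell^1$ norm, and $\|\cdot\|_{\mathbb T}$ for the Euclidean distance to the integer lattice. Lemmas 4–8 are in the Appendix.

Consider triples $\omega=(U,V,\Sigma)$ with $U\in\mathbb S_p$, $V\in\mathbb S_n$ and $\Sigma$ positive diagonal. Let $\Pi$ be the orthogonal projection of $\mathbb R^{p\times n}$ onto $\mathcal T=\{tV^T+Us^T:t\in\mathbb R^{p\times k},\,s\in\mathbb R^{n\times k}\}$. Let $g_\tau$ be the $N(0,\tau\,\mathrm{Id})$ density on $\mathcal T$, and put
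$$R(X,\omega)=\Pi X-U\Sigma V^T .$$
We call $\omega$ a *frame* of $X$ if $R(X,\omega)=0$, that is, if $XV=U\Sigma$ and $X^TU=V\Sigma$. The frame is *selected* if $\Sigma=\operatorname{diag}(\sigma_{i_a})$. Sums over frames are divided by $2^k$ to account for signs. Put
$$H=\begin{pmatrix}0&X\\X^T&0\end{pmatrix},\qquad 
\mathcal J(X)=\prod_{a=1}^k\Big(\sigma_{i_a}^{n-p}\prod_{b\notin\{i_1,\dots,i_a\}}|\sigma_b^2-\sigma_{i_a}^2|\Big).$$
Also put $\Theta_a=n^{-1-2\varepsilon}\sum_\lambda(\lambda-\sigma_{i_a})^{-2}$, where $\lambda$ runs over the other eigenvalues of $H$.

Fix a large constant $K$. Let $\Omega$ be the set of matrices $X$ with the following three properties:

- All $\sigma_i$ lie in $[2\sqrt n/K,K\sqrt n/2]$.
- The entries of $(H-z)^{-1}$ are at most $n^{-1/2+\varepsilon/2}$ in modulus when $\Im z\ge n^{-1/2}$ and $\Re z\ge\sqrt n/K$.
- For all $x$, $\#\{i:\sqrt n\sigma_i\ge x\}$ is within $n^\varepsilon$ of its Marčenko–Pastur value $\bar N(x)$.

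The function $\bar N$ is $C$-Lipschitz. Let $\Omega^+$ be the $|\cdot|_1$-neighborhood of $\Omega$ of radius $n^{1/4}$.

There are $\gamma>0$ and a random variable $\Delta\in[\gamma,1/\gamma]$ such that
$$|\mathrm Ee^{i\langle\theta,X\rangle}|\le\exp(-\gamma\mathrm E\|\Delta\theta\|_{\mathbb T}^2)\le\mathrm E\exp(-\gamma\|\Delta\theta\|_{\mathbb T}^2).\tag{3.1}$$
Indeed, for one entry $x$ and an independent copy $x'$, we have $|\mathrm Ee^{i\theta x}|^2=1-\mathrm E(1-\cos\theta(x-x'))$. Restrict the last expectation to $|x|,|x'|\le C$ and $|x-x'|\ge c$. The bound (3.1) survives shifts, sign changes, addition of independent noise, and conditioning on $|x_{ij}|\le\log n$.

We use two arithmetic conditions. Put $\varepsilon_1=y(1-y)/100$.

- A matrix $W$ in $\mathbb S_p$ or $\mathbb S_n$ is *spread up to $T$* if, whenever $n^{1/2-\varepsilon/2}\le|s|\le T$, at most $\varepsilon_1n$ coordinates of $Ws$ are within $n^{-\varepsilon}$ of an integer.
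- A matrix $U\in\mathbb S_p$ is *$(\Lambda,T)$-regular* if $\|Us\|_{\mathbb T}^2\ge\min(|s|^2/4,\Lambda)$ for $|s|\le T\sqrt\Lambda$. Here we always require $\sqrt n\le\Lambda\le n$ and $n^{1/5}\le T\le e^{r_0\Lambda}$, where $r_0$ is a sufficiently small constant.

Split the $p$ rows into $L=\lceil n^{1/3}\rceil+1$ nearly equal groups. Let $U_{(l)}$ be $U$ with the rows outside the $l$th group set to zero. Let $\mathcal U$ be the set of $U\in\mathbb S_p$ such that $U_{(l)}^TU_{(l)}\ge\mathrm{Id}/n$ for all $l$ and
$$\|Us\|_{\mathbb T}^2\ge\min(|s|^2/4,c_1n)\quad\text{for }|s|\le e^{c_1n}.\tag{3.2}$$
For small $c_1$, $\mu(\mathcal U^c)$ is negligible. To see this, obtain $U$ by orthonormalizing a matrix $G$ with $N(0,1/p)$ entries. For $|s|\le c\sqrt n$, use the rows of $G$ of norm at most $C/\sqrt n$. For each larger $s$, we have $\|Gs\|_{\mathbb T}^2\ge c'n$ with probability $1-e^{-c'n}$, and we take a union bound over a $1$-net.

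Call a function $F$ on $\mathbb S_p$ *polynomially smooth* if it is even in each column, $|F|\le1$, and its derivatives of order $j$ are at most $n^{C_j}$ for some fixed sequence $(C_j)$.

**Proposition 1.** *If $F$ is polynomially smooth, then $|\mathrm EF(U(X))-\int F\,d\mu|\le n^{-\varepsilon/2}$ for large $n$. This is uniform in $F$, in the indices and in the law of the entries, given $(C_j)$ and $K_0$.*

**Proposition 2.** *There are $r,c,C_1>0$ with the following property. If $e^{-rn}\le\tau\le\tau_1:=n^{-C_1}$, then the laws of $U(X+\sqrt\tau Z)$ and $U(X+\sqrt{\tau_1}Z)$, restricted to $\mathcal U$, differ by at most $n^{-c}$ in total variation.*

These two propositions imply Theorem 1. Let $\tau\ge\tau_1$, and let $F$ be measurable and even in each column, with $|F|\le1$. Let $O$ be Brownian motion on $SO(p)$ at time $n^{-C}$, and put $F_1(U)=\mathrm EF(OU)$. Then $F_1$ is polynomially smooth, by iterating (3.10) below. Given $X$ and $O$, the laws of $X+\sqrt\tau Z$ and $O(X+\sqrt\tau Z)$ are within $|(O-\mathrm{Id})X|/\sqrt\tau$ in total variation. For large $C$ we may thus replace $F$ by $F_1$, with error $1/n$.

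Proposition 1, applied to $(X+\sqrt\tau Z)/\sqrt{1+\tau}$, now proves the theorem for $\tau\ge\tau_1$. Since $\mu(\mathcal U^c)$ is negligible, Proposition 2 extends it to $\tau\ge e^{-rn}$.

### 3.1. Polynomial scales

We write $F$ for $F(U(X))$, and $\partial^\alpha$ for derivatives in the entries of $X$. Let $\chi=\prod_a\chi_0(\Theta_a)$, where $\chi_0$ is a smooth cutoff equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. By Lemma 4(a) and rigidity,
$$\mathrm P(\chi<1)\le n^{-0.8\varepsilon}.\tag{3.3}$$

A *weight* is a smooth function $Q(X)$ that vanishes outside the support of $\chi$ and satisfies
$$|\partial^\beta Q|\le C_\beta n^{-(1/2-2\varepsilon)|\beta|}\ \text{ on }\Omega^+,\qquad|\partial^\beta Q|\le(n+\|X\|)^{C_\beta}\ \text{ everywhere}.$$
By Lemma 4(b) and Cauchy's estimate, $\chi$ is a weight. In Lemmas 1 and 2 we allow the signs of some entries in one column of $X$ to be reversed.

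#### 3.1.1. A preliminary bound

**Lemma 1.** *Let $F$ be polynomially smooth and $Q$ a weight. For each fixed $|\alpha|$, each position $e_0$ and each $|x_0|\le\log n$,*
$$\big|\mathrm E[Q\,\partial^\alpha F\mid x_{e_0}=x_0]\big|\le Cn^{-|\alpha|/800}.$$

**Proof.** *Step 1. Reduction to a small block.* All expectations are conditional on $x_{e_0}=x_0$. Put $\Psi(x)=\mathrm EQ(X)F(U(X+x))$, where the matrix $x$ is supported on the positions in $\alpha$. We must bound $\partial^\alpha\Psi(0)$.

Fix $D$ and then a large $D_1$. All derivatives are polynomially bounded, so the following changes cost $O(n^{-D})$. We condition on $|x_{ij}|\le\log n$ for all $i,j$. We add to each entry except $x_{e_0}$ an independent variable uniform on $[-n^{-D_1},n^{-D_1}]$. We replace $\partial^\alpha\Psi(0)$ by a difference quotient with step $n^{-D_1}$. Let $\tau=n^{-D_2}$, with $D_2$ much larger than $D_1(1+|\alpha|)$.

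Let $m=\lceil n^{1/200}\rceil$. Independently of $X$, choose at random disjoint row sets $I_1,I_2,I'$ and disjoint column sets $J_1,J_2,J'$, of sizes $m,m,m^{10}$, such that $I_1\times J_1$ contains the positions in $\alpha$. Put $I=I_1\cup I_2$ and $J=J_1\cup J_2$. The *block* consists of the *core* $I\times J$ and the *arms* $I\times J'$ and $I'\times J$.

Let $X^0$ be $X$ with the block set to zero. By Lemma 4, we need only consider $X^0$ within $|\cdot|_1$-distance $n^{1/5}$ of $\Omega$ whose selected singular values are isolated by at least $n^{-1/2-\varepsilon}/2$. Put $\mathcal J_0=\mathcal J(X^0)$.

Consider the selected frames of the matrices $X^0+Y+Y'$, where $Y$ is supported on the block with entries at most $2\log n$, and $|Y'|\le n^{-10}$. Their entries satisfy $|U_{ia}|,|V_{ja}|\le Cn^{-1/2+\varepsilon/4}$. Write $U_A$ for the restriction of $U$ to the rows in $A$. Let $\mathcal G$ consist of those frames for which, for $A=I_1,I_2,I'$, we have $\|(p/|A|)U_A^TU_A-\mathrm{Id}\|\le1/\log n$ and
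$$\#\big\{i\in A:\|U_i\cdot s\|_{\mathbb T}\ge\tfrac12n^{-\varepsilon}\min(1,|s|/\sqrt n)\big\}\ge0.9|A|\quad\text{for all }|s|\le1/\tau,\tag{3.4}$$
and for which the analogous statements hold for $V$.

At each point $x$ of the difference quotient, the selected frame of $X+x+\sqrt\tau Z$ lies in $\mathcal G$ except with negligible probability. Indeed, it is spread by Lemma 7(a), and random subsets inherit this by Hoeffding's inequality and a net in $s$. The case $|s|<n^{1/2-\varepsilon/2}$ of (3.4) follows by scaling. By Lemma 5(d) we may therefore replace $\Psi$ by
$$\Psi_\tau(x)=\mathrm E\Big[Q(X)\mathcal J(X+x)\int_{\mathcal G}F(U)g_\tau(R(X+x,\omega))\,d\omega\Big].$$
The same lemma gives
$$\mathcal J_0\int_{\mathcal G}g_\tau(R(X^0+Y,\omega))\,d\omega\le C\qquad\text{if }|Y|_1\le n^{1/5}.\tag{3.5}$$

It suffices to bound $\partial^\alpha\Psi_\tau(x)$ for $|x|\le1$. Condition on the choice of the block and on $X^0$, and apply Leibniz's rule. Expand $Q(X)\partial^{\alpha-\beta}\mathcal J(X+x)$ in the block entries. The coefficients of degree $d$ are $O(\mathcal J_0n^{-(|\alpha-\beta|+d)/3})$, and the block has $\ell^1$ norm at most $m^{12}$. By (3.5), the remainder at a large fixed order contributes $O(n^{-D})$. For each monomial, we condition on the boundedly many entries in it. Thus it is enough to prove that, with boundedly many entries fixed, the function $\Phi_\omega(x)=\mathrm Eg_\tau(R(X+x,\omega))$ satisfies
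$$\mathcal J_0\int_{\mathcal G}|\partial^\beta\Phi_\omega(x)|\,d\omega\le Cm^{-|\beta|/4},\qquad|x|\le1.\tag{3.6}$$

*Step 2. One column of an arm.* Fix $\omega\in\mathcal G$. Let $\xi=(\xi^1,\xi^2)\in\mathbb R^{I_1}\times\mathbb R^{I_2}$ be a column of $I\times J'$ with no fixed entry and no reversed sign. Put $b^\nu=\sqrt{p/m}\,U_{I_\nu}^T\xi^\nu$.

By (3.1), the characteristic function of $b^\nu$ is at most $e^{-c|s|^2}$ for $|s|\le\sqrt m\,n^{-\varepsilon}$. By (3.4), it is at most $\exp(-cmn^{-4\varepsilon})$ from there up to $|s|=n^{D_1+1}$. Beyond this point, the uniform noise makes its integral negligible. Hence the density $f_\nu$ of $b^\nu$ converges uniformly to the standard normal density.

Let $\vartheta$ be a unit vector orthogonal to the columns of $U_{I_1}$. The Fourier transform of $f_1(b)\mathrm E[\vartheta\cdot\xi^1\mid b^1=b]$ is $\mathrm E[\vartheta\cdot\xi^1e^{is\cdot b^1}]$. For $|s|\le\log n$ it is $O(n^\varepsilon m^{-1/2})$, because the term linear in $s$ cancels. Its integral over $|s|>\log n$ is negligible, as before. So $\mathrm E[\vartheta\cdot\xi^1\mid b^1=b]\to0$ uniformly on bounded sets.

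Let $w$ be the difference of two conditionally independent copies of $\xi^1$ given $b^1$, replaced by $0$ if $|b^1|$ exceeds a large constant. The fourth moment of $\vartheta\cdot\xi^1$ is bounded, and therefore
$$U_{I_1}^Tw=0,\qquad|w|\le C\sqrt m\log n,\qquad\mathrm E(\vartheta\cdot w)^2\ge1.\tag{3.7}$$
If $|b^1+b^2|\le C$, the conditional density of $b^1$ given $b^1+b^2$ is at least $cf_1$ on bounded sets. In that case Jensen's inequality gives, for every $\theta\in\mathbb R^I$,
$$1-\big|\mathrm E[e^{i\theta\cdot\xi}\mid b^1+b^2]\big|^2\ge c\,\mathrm E(1-\cos\theta_{I_1}\!\cdot w).\tag{3.8}$$
The same holds for the rows of $I'\times J$. There, the reversed signs allow at most two different laws of $w$.

*Step 3. High frequencies.* Let $\mathcal T_0$ be the image under $\Pi$ of the matrices supported on the core. Its dimension $d_0$ is at most $4km$. Let $\mathcal F$ be generated by the vectors $b^1+b^2$ of all columns and rows treated in Step 2, together with the boundedly many columns and rows excluded there.

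The component of $R(X+x,\omega)$ orthogonal to $\mathcal T_0$ is $\mathcal F$-measurable and does not depend on $x$. Indeed, let $\xi$ be supported on $I$ with $U^T\xi=0$. Choose $\zeta$ supported on $J$ with $V^T\zeta=V^Te_j$. Then $\Pi(\xi e_j^T)=\Pi(\xi\zeta^T)\in\mathcal T_0$. Write $g^\perp$ for the factor of $g_\tau$ belonging to that component. Then
$$\Phi_\omega(x)=\mathrm E\Big[\frac{g^\perp}{(2\pi)^{d_0}}\int_{\mathcal T_0}e^{-\tau|\theta|^2/2+i\langle\theta,x-U\Sigma V^T\rangle}\varphi(\theta)\,d\theta\Big],\qquad\varphi(\theta)=\mathrm E[e^{i\langle\theta,X\rangle}\mid\mathcal F].$$

Let $\mathcal A$ be the event that an arm has operator norm above $Cm^5$. It does not depend on $\omega$, and $\mathrm P(\mathcal A)\le e^{-m^{10}}$. Off $\mathcal A$, we have $|b^1+b^2|\le C$ for $90\%$ of the lines of each arm. We claim that, off $\mathcal A$,
$$|\varphi(\theta)|\le e^{-m^{5/4}}\quad\text{if }|\theta|\le n/\sqrt\tau\text{ and }\max_{e\in I_1\times J_1}|\theta_e|>m^{-1/4}.\tag{3.9}$$

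Write $\theta=tV^T+Us^T$ with $|t|,|s|\le|\theta|$. Let $t^\perp$ be the part of $t_{I_1}$ orthogonal to the columns of $U_{I_1}$, and define $s^\perp$ similarly. Given $\mathcal F$, the lines of the arms and the core entries are independent.

Suppose that $|t^\perp|\ge\sqrt n/m^2$. By (3.7), $|t_{I_1}^Tw|\ge|t^\perp|/2$ with probability at least $c/(m\log^2n)$. Apply (3.8) to each column $j\in J'$ with $|b^1+b^2|\le C$; the argument of the cosine is $V_j\cdot t_{I_1}^Tw$. By (3.4) for $V$,
$$|\varphi(\theta)|\le\exp\big(-cm^{10}n^{-2\varepsilon}m^{-4}/(m\log^2n)\big)\le e^{-m^4}.$$
The case $|s^\perp|\ge\sqrt n/m^2$ is the same, using the rows with the more frequent law of $w$.

In the remaining case, $\theta_{ij}=U_i\cdot AV_j+O(n^\varepsilon m^{-2})$ on $I_1\times J_1$ for some $k\times k$ matrix $A$. The hypothesis of (3.9) forces $\|A\|\ge nm^{-1/3}$. Applying (3.4) first to $V$ and then to $U$, we get $\|\Delta\theta_{ij}\|_{\mathbb T}\ge cn^{-2\varepsilon}m^{-1/3}$ for at least $0.8m^2$ core entries. Since $m^{4/3}n^{-4\varepsilon}\gg m^{5/4}$, the bound (3.1) proves (3.9).

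*Step 4. Integration over $\omega$.* For all values of the block entries,
$$\mathcal J_0\int_{\mathcal G}g^\perp d\omega\le n^{Cm}.$$
To prove this, note that the nonzero singular values of $\Pi$ on the core are at least $c\sqrt{m/n}$. Also $|R(X,\omega)|\le m^{11}n^{-1/2+\varepsilon}$ on $\mathcal G$. So the $\mathcal T_0$-component of $R$ equals $\Pi Y_*$ for a core matrix with $|Y_*|\le m^{11}$. If $Y$ is a core matrix with i.i.d. $N(0,m^{24})$ entries, it follows that
$$g^\perp\le n^{Cm}\,\mathrm E_Y\big[g_\tau(R(X+Y,\omega))\,1_{\{|Y|\le m^{15}\}}\big].$$
The law of $Y$ does not depend on $\omega$, so (3.5) applies.

Let $\Phi^{\rm low}_\omega$ be the part of $\Phi_\omega$ coming from $\max_{I_1\times J_1}|\theta_e|\le m^{-1/4}$. By (3.9), for every $x$, the difference $\Phi_\omega-\Phi_\omega^{\rm low}$ and its derivatives have $L^1(\mathcal J_0d\omega)$ norm at most $n^{Cm}e^{-m^{5/4}}$.

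We have $\partial^\beta\Phi^{\rm low}_\omega=\Phi^{\rm low}_\omega*\partial^\beta\kappa$, where $\hat\kappa$ is a Gevrey bump function equal to one on the frequency box. Here $\|\partial^\beta\kappa\|_{L^1}\le Cm^{-|\beta|/4}$ and $|\partial^\beta\kappa(x)|\le C\exp(-c|m^{-1/4}x|^{1/2})$. The norm of $\Phi_\omega^{\rm low}(x)$ is at most $C$ for $|x|\le m^5$, by (3.5), and at most $n^{Cm}$ for all $x$. This proves (3.6). $\square$

#### 3.1.2. Improvement of the bound

We use the cumulant expansion [Lytova and Pastur (2009), Proposition 3.1]
$$\mathrm E[x_ef]=\sum_{l=1}^{l_0}\frac{\kappa_{l+1}}{l!}\mathrm E\,\partial_e^lf+\text{remainder},$$
where $\kappa_l$ are the cumulants of $x_e$. For our functions, the remainder is at most $C\sup_{|x_0|\le\log n}|\mathrm E[\partial_e^{l_0+1}f\mid x_e=x_0]|$ plus a negligible term. By Lemma 1, it is smaller than any prescribed power of $n$ once $l_0$ is large. We omit such remainders.

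**Lemma 2.** *For $F$, $Q$ and $\alpha$ as in Lemma 1, and every $D$,*
$$|\mathrm EQ\,\partial^\alpha F|\le Cn^{-(1/2-3\varepsilon)|\alpha|}\,\mathrm E|F|+O(n^{-D}).$$

**Proof.** Put $\mathsf D_e=\sqrt n\,\partial_e$ and $M=n^{1/2-1/800}$. Consider the statement that, for all $Q$ and $\alpha$,
$$|\mathrm EQ\mathsf D^\alpha F|\le C\big(n^{3\varepsilon|\alpha|}\mathrm E|F|+n^{-b}M^{|\alpha|}\big).$$
Lemma 1 gives it for $b=0$. For $\alpha=0$ it holds for every $b$. We show that if it holds for $b$, then it holds for $b+1/1600$.

Let $\Pi$ belong to the selected frame of $X$. A small perturbation $Y$ with $\Pi Y=0$ does not change this frame. Hence
$$\mathsf D_eF=\sum_{e'}\Pi_{ee'}\mathsf D_{e'}F .$$
For $e=(i,j)$ and $e'=(i',j')$, put $\pi_{ee'}=(1_{i=i'}+1_{j=j'})/n+1/n^2$, so that $\sum_{e'}\pi_{ee'}\le3$. By Lemma 4(b), $Q\Pi_{ee'}$ is $n^\varepsilon\pi_{ee'}$ times a weight. Moreover
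$$\sqrt n\,Q\sum_{e'}\Pi_{ee'}x_{e'}=\sqrt n\,Q\,(U\Sigma V^T)_e$$
is $n^\varepsilon$ times a weight.

Write $\mathsf D^\alpha=\mathsf D^{\alpha'}\mathsf D_e$ and $f_{e'}=Q\Pi_{ee'}\mathsf D^{\alpha'}F$. By Leibniz's rule, $Q\mathsf D^\alpha F-\sum_{e'}\mathsf D_{e'}f_{e'}$ is a sum of terms $n^{3\varepsilon q}Q'\mathsf D^\beta F$ with $Q'$ a weight, $|\beta|=|\alpha|-q$ and $q\ge1$. Their coefficients have bounded sum. Each such term obeys the improved bound, since $n^{3\varepsilon}/M\le n^{-1/1600}$.

The cumulant expansion gives
$$\sum_{e'}\mathrm E\mathsf D_{e'}f_{e'}=\sqrt n\sum_{e'}\mathrm Ex_{e'}f_{e'}-\sum_{l\ge2}\sum_{e'}\frac{\kappa_{l+1}}{l!}n^{-(l-1)/2}\,\mathrm E\mathsf D_{e'}^lf_{e'} .$$
The first sum on the right is a term of the type just treated, with $q=1$. In the second, suppose that $q$ of the $l$ derivatives fall on $Q\Pi_{ee'}$. We obtain a derivative of $F$ of order $|\alpha|+l-1-q$, with the factor $A=n^{\varepsilon+2\varepsilon q-(l-1)/2}$. Since $An^{3\varepsilon(l-1-q)}\le1$ and $AM^{l-1-q}\le n^{-1/1600}$, these terms also obey the improved bound. $\square$

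#### 3.1.3. Proof of Proposition 1

Let $\mathcal L_{ii'}$, $i<i'$, generate the rotations of the coordinate planes of $\mathbb R^p$. Let $P_t$ be the semigroup generated by $\sum\mathcal L_{ii'}^2$; it commutes with each $\mathcal L_{ii'}$. The Ricci curvature of $SO(p)$ is $\varkappa=(p-2)/2$. By Theorem 4.7.2 of Bakry, Gentil and Ledoux (2014),
$$\sum_{i<i'}(\mathcal L_{ii'}P_tf)^2\le\frac{\varkappa}{e^{2\varkappa t}-1}\|f\|_\infty^2.\tag{3.10}$$
Hence the functions $F_{ii'}=-\int_0^\infty\mathcal L_{ii'}P_tF\,dt$ are polynomially smooth, and
$$F-\int F\,d\mu=\sum_{i<i'}\mathcal L_{ii'}F_{ii'},\qquad\sum_{i<i'}|F_{ii'}|\le p\Big(\sum_{i<i'} F_{ii'}^2\Big)^{1/2}\le C\sqrt n .\tag{3.11}$$

Put $f=\chi F_{ii'}(U(X))$. The cutoff $\chi$ is invariant under rotations, and $U(OX)=OU(X)$ up to signs. So $\chi\mathcal L_{ii'}F_{ii'}=\sum_j(x_{i'j}\partial_{ij}-x_{ij}\partial_{i'j})f$. In the cumulant expansion the terms with $l=1$ cancel, which leaves
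$$\mathrm E\chi\mathcal L_{ii'}F_{ii'}=\sum_j\sum_{l\ge2}\frac{\kappa_{l+1}}{l!}\mathrm E(\partial_{i'j}^l\partial_{ij}-\partial_{ij}^l\partial_{i'j})f .$$
By Lemma 2 and (3.11), the terms with $l\ge3$, summed over $i,i',j$, are $O(\sqrt n\cdot n\cdot n^{-2+12\varepsilon})$.

For $l=2$, the function $h=\partial_{i'j}^2\partial_{ij}f$ changes sign when column $j$ does. We reverse the signs of that column one entry at a time, which writes $2\mathrm Eh$ as a sum of $p$ differences. The variables $x_e$ and $-x_e$ have the same first two moments. By Taylor's formula, each difference therefore equals $\sum_{l'=3}^{l_0}c_{l'}\mathrm E\partial_e^{l'}h$ with bounded $c_{l'}$, up to a remainder as above. The expectation is taken under an intermediate law that does not depend on $i,i'$. By Lemma 2 and (3.11), these terms total $O(\sqrt n\cdot np\cdot n^{-3+18\varepsilon})$. The same holds with $i$ and $i'$ exchanged.

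Thus $|\mathrm E\chi(F-\int F\,d\mu)|\le n^{-1/3}$, and (3.3) completes the proof. $\square$

### 3.2. Exponential scales

Let $T=e^{rn}$, with $r$ so small that every $U\in\mathcal U$ is $(c_1n,T^6)$-regular. Let $1/T\le\tau\le\tau_0=n^{-C_0}$, where $C_0$ will be large. Put $\tilde X=X+\sqrt\tau Z$.

#### 3.2.1. Resonant frequencies

Call a $p\times n$ matrix *almost bounded* if, after deleting at most $n^{1/3}$ rows and $n^{3/5}$ columns, all its entries are at most $n$ in modulus.

**Lemma 3.** *Let $U\in\mathcal U$ and $\Delta\in[\gamma,1/\gamma]$. Then*
$$\iint\exp(-\gamma\|\Delta\theta\|_{\mathbb T}^2)\,d\theta\,dV\le\exp(-cn^{1.1}),$$
*where $V$ ranges over the matrices spread up to $T^4$, and $\theta$ over the elements of $\mathcal T$ with $|\theta|\le T$ that are not almost bounded.*

**Proof.** Put $\ell=n^{1/10}$. Write $\Delta\theta=tB^T+Us^T$ with $B=\sqrt nV$ and $U^Tt=0$. If $b_j,s_j$ are the rows of $B,s$, then
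$$\mathcal E:=\|\Delta\theta\|_{\mathbb T}^2=\sum_j\|tb_j+Us_j\|_{\mathbb T}^2 .$$

Let $\mathcal I$ be the function of Lemma 6, with exponent $\gamma/2$. A standard normal $n\times k$ matrix can be written as $B'=B\Gamma^{-1}$, with $V$ uniform and $\Gamma$ symmetric and independent of $V$. With probability at least $1/2$, $\|\Gamma^{\pm1}\|\le2$. For every $k\times k$ matrix $A$,
$$tB^T+Us^T=(t\Gamma+UA)B'^T+U(s-B'A^T)^T .$$
Average over such $\Gamma$ and over $\|A\|\le1$. The integral of $e^{-\gamma\mathcal E/2}$ over any set of values of $t$ is then at most
$$e^{Cn\log n}\int\mathcal I(t')^ne^{-|t'|^2/T^2}dt',$$
where $t'=t\Gamma+UA$ ranges over the corresponding set.

By Lemma 6(b), the region $\mathcal E\ge n\ell$ therefore contributes at most $e^{-cn\ell}$. So does the set of $t$ for which $\mathcal I(t\Gamma+UA)\le e^{-\ell}$ for all these $\Gamma,A$, because Lemma 6(b) needs only $\lceil(p+n)/2\rceil$ of the $n$ factors.

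Suppose now that $\mathcal E<n\ell$, that $V$ is spread up to $T^4$, and that $\mathcal I(t\Gamma+UA)>e^{-\ell}$ for some $\Gamma,A$. It remains to prove that $\theta$ is almost bounded.

By Lemma 6(a), the set
$$\mathcal B=\{b\in\mathbb R^k:|b|\le C\sqrt\ell,\ \|tb+Us\|_{\mathbb T}^2\le C\ell\text{ for some }s\in\mathbb R^k,\ |s|\le nT\}$$
has volume at least $e^{-2\ell}$. Also, at least $0.8n$ indices $j$ satisfy $|b_j|^2\le10k$ and $\|tb_j+Us_j\|_{\mathbb T}^2\le10\ell$. Let $\beta$ be $0$ with probability $1/2$, and otherwise uniform on the vectors $\pm b_j$ with these indices. Its Fourier transform $\mathrm Ee^{2\pi i\xi\cdot\beta}$ is nonnegative. Since $V$ is spread, it is at most $1-cn^{-2\varepsilon}$ for $n^{-\varepsilon/2}\le|\xi|\le T^3$.

Consider the sum of independent terms
$$b'-b''+\beta_1+\dots+\beta_N+T^{-2}\zeta,\qquad N=\lceil\ell n^{3\varepsilon}\rceil .$$
Here $b',b''$ are uniform on $\mathcal B$, the $\beta_i$ are copies of $\beta$, and $\zeta$ has a fixed smooth, compactly supported, positive definite density. The Fourier transform of the sum is nonnegative. We invert it at a point $b$ with $|b|\le1$. The frequencies $|\xi|\le n^{-\varepsilon/2}$ contribute at least $cn^{-k}$. By Plancherel's identity, the others contribute at most $e^{2\ell}(\exp(-c\ell n^\varepsilon)+C/T)$ in absolute value. So the density is positive at $b$.

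By the triangle inequality, every $|b|\le1$ thus has a vector $s(b)$ with
$$|s(b)|\le n^2T,\qquad\|tb+Us(b)\|_{\mathbb T}\le CN\sqrt\ell\le\varrho:=n^{0.16}.$$

We next show that $s(b)$ is nearly linear. For a coordinate vector $e$ and $x\in[0,1)$, put $h(x)=s(xe)-xs(e)$. Let $x'=2x-\iota\in[0,1)$, with $\iota\in\{0,1\}$. Then
$$\|U(s(x'e)+\iota s(e)-2s(xe))\|_{\mathbb T}\le4\varrho .$$
By (3.2), $|h(x')-2h(x)|\le8\varrho$. Since $h$ is bounded, $\sup|h|\le8\varrho$.

Put $t_*=t+U(s(e_1),\dots,s(e_k))$. We have shown that $\|xt_*e\|_{\mathbb T}\le9\varrho$ for all $x\in[0,1)$. Averaging the square over $x$ gives $\sum_{i,a}\min(1,(t_*)_{ia}^2)\le C\varrho^2$. After deleting at most $C\varrho^2\le n^{1/3}$ rows, $t_*$ therefore has norm at most $C\varrho$.

Write $\Delta\theta=t_*B^T+Us_*^T$. Delete the columns $j$ with $|b_j|>n^{1/4}$ or $\|tb_j+Us_j\|_{\mathbb T}>n^{0.45}$; there are fewer than $n^{3/5}$. For the others, $\|Us_{*j}\|_{\mathbb T}\le n^{0.45}+C\varrho n^{1/4}$, and (3.2) gives $|s_{*j}|\le\sqrt n$. The remaining entries of $\theta$ are thus $O(\sqrt n)$. $\square$

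#### 3.2.2. Insertion of noise

For $z=(z_1,\dots,z_L)$ with $z_l\in\mathbb R^{n\times k}$, put
$$Y=Y(U,z)=\sum_{l=1}^LU_{(l)}z_l^T.\tag{3.12}$$
Let $\mathcal J(X,\omega,z)$ be the polynomial of Lemma 5, and let $q$ be the function of Lemma 8. Define
$$\rho_\tau(U;z)=\int\mathrm E\big[q(\tilde X,\Sigma)\,\mathcal J(\tilde X,\omega,z)\,\delta(R(\tilde X+Y,\omega))\big]\,dV\,d\Sigma,$$
where $\delta$ is the Dirac function on $\mathcal T$. By Lemma 5(a), this is the density of the signed measure $\mathrm E\sum q\operatorname{sgn}(\mathcal J)\delta_U$, the sum running over the $z$-frames of $\tilde X$. By Lemma 8, $\rho_\tau(\cdot\,;0)$ is within $n^{-c}$ in $L^1$ of the density of $U(\tilde X)$.

Lemma 5(b) and the Cauchy–Schwarz inequality show that, for every $z$,
$$\text{an event of probability }P\text{ contributes at most }n^{CL}\sqrt P\text{ to }\rho_\tau(\cdot\,;z)\text{ in }L^1.\tag{3.13}$$
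Let $\rho_\tau^s$ be the integral restricted to $V$ spread up to $T^4$. By (3.13) and Lemma 7(b),
$$\|\rho_\tau(\cdot\,;z)-\rho_\tau^s(\cdot\,;z)\|_{L^1(\mathcal U)}\le e^{-cn},\qquad|z|\le1.\tag{3.14}$$

We now construct a signed law for $z$. By the extremal property of Chebyshev polynomials, a polynomial $f$ of degree at most $n^3$ satisfies $|f(0)|\le(1+1/n)\sup_{[n^{-20},n^{-10}]}|f|$. By the Hahn–Banach theorem there is a signed measure $\nu$ on this interval, of total variation at most $1+1/n$, with $\int f\,d\nu=f(0)$ for all these $f$.

Put $\kappa=\int N(0,v\,\mathrm{Id}_k)\,\nu(dv)$. Then $\delta_0-\kappa$ annihilates the polynomials of degree at most $2n^3$. Expanding the exponential to order $n^3$, we get
$$\Big|\int\zeta^\beta e^{is\cdot\zeta}(\delta_0-\kappa)(d\zeta)\Big|\le e^{-n^3}\qquad\text{for }|\beta|\le Cn,\ |s|\le n^2.\tag{3.15}$$
Define signed measures on $\mathbb R^{n\times k}$ and on $(\mathbb R^{n\times k})^L$ by
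$$\mathcal N_0=\sum_{J\subset\{1,\dots,n\},\ |J|\le n^{3/5}}(\delta_0-\kappa)^{\otimes J}\otimes\kappa^{\otimes J^c},\qquad\mathcal N=\delta_0-(\delta_0-\mathcal N_0)^{\otimes L}.$$
Expanding the products shows that $\mathcal N$ is a signed mixture, of total weight at most $\exp(n^{0.95})$, of centered normal laws. Each of these laws has independent entries with variances at most $n^{-10}$. For each of them there are $l$ and $|J|\le n^{3/5}$ such that the rows of $z_l$ outside $J$ have variances at least $n^{-20}$.

We claim that
$$\Big\|\rho_\tau(\cdot\,;0)-\int\rho_\tau(\cdot\,;z)\,\mathcal N(dz)\Big\|_{L^1(\mathcal U)}\le e^{-cn}.\tag{3.16}$$
The set $|z|>1$ has $|\mathcal N|$-measure at most $e^{-n^3}$. So by (3.13) and (3.14) we may replace $\rho_\tau$ by $\rho^s_\tau$.

Write the Dirac function as a Fourier integral over $\theta\in\mathcal T$, and expand $q\mathcal J$ in monomials of $\tilde X$ and $z$. The coefficients have absolute sum at most $\exp(Cn^{1.05}\log n)$. A monomial in $\tilde X$ involves at most $Cn^{1.05}$ entries. Applying (3.1) to the other entries, we get
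$$\big|\mathrm E\,\tilde X^\alpha e^{i\langle\theta,\tilde X\rangle}\big|\le\exp(Cn^{1.05}\log n-\tau|\theta|^2/4)\,\mathrm E\exp(-\gamma\|\Delta\theta\|_{\mathbb T}^2).$$
The variable $z$ enters through
$$\int z^\beta e^{i\langle\theta,Y\rangle}(\delta_0-\mathcal N_0)^{\otimes L}(dz),\qquad\langle\theta,Y\rangle=\sum_{l,j}z_{l,j}\cdot U_{(l)}^T\theta_j,\tag{3.17}$$
where $\theta_j$ is the $j$th column of $\theta$ and $z_{l,j}$ is the $j$th row of $z_l$. This integral is always at most $e^n$ in modulus. Hence the region $|\theta|>T$ contributes at most $e^{-cT}$. By Lemma 3, the remaining $\theta$ that are not almost bounded contribute at most $\exp(-cn^{1.1})$.

Let $\theta$ be almost bounded. Some group $l$ contains no deleted row, and so $|U_{(l)}^T\theta_j|\le n^2$ for all but $n^{3/5}$ indices $j$. The measure $\delta_0-\mathcal N_0$ is the sum of $(\delta_0-\kappa)^{\otimes J}\otimes\kappa^{\otimes J^c}$ over $|J|>n^{3/5}$. Each such $J$ contains an index to which (3.15) applies. Thus (3.17) is at most $e^{-n^3+Cn}$, while the region $|\theta|\le T$ has volume at most $e^{Cn^2}$. This proves (3.16).

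#### 3.2.3. Proof of Proposition 2

We show that $\rho_\tau(\cdot\,;0)$ is exponentially close to a polynomial in $\tau$.

Call a function *tame* if its derivatives of each order $j\le3n^3$ are bounded by $n^{C(j+1)}$. Since $j!\le n^{4j}$, products and compositions of boundedly many tame functions are tame. By Cauchy's estimate, so are functions that are holomorphic and polynomially bounded on a complex $n^{-C}$-neighborhood. Tame cutoffs at any polynomial scale are obtained by convolving an indicator with $4n^3$ uniform densities.

Fix one normal law in the mixture $\mathcal N$, with its $l$ and $J$. By (3.13) and Lemma 4(a), at a cost of $e^{-cn}$ we may assume that $\|X\|\le K\sqrt n$ and that the columns of $X$ outside $J$ form a matrix with least singular value at least $c\sqrt n$. We may also insert a tame cutoff to $|z|\le1$. Fix such an $X$, fix $U\in\mathcal U$, and fix all of $z$ except the rows $\zeta$ of $z_l$ outside $J$.

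Put $X'=X+Y$ and $P=\mathrm{Id}-UU^T$. We identify $R(X',\omega)$ isometrically with
$$R(V,\Sigma,\zeta)=(PX'V,\ X'^TU-V\Sigma),$$
which takes values in a fixed Euclidean space. Conditionally on $R(\tilde X+Y,\omega)=0$, the matrix $\tilde X$ is distributed as $X-R(X',\omega)+\sqrt\tau(Z-\Pi Z)$. Since $q\mathcal J$ is a polynomial in $\tilde X$, the quantity to be studied has the form
$$\sum_{j\le Cn^{1.05}}\tau^j\int w_j\,g_\tau(R)\,dV\,d\Sigma\,d\zeta .$$
Each $w_j$ is compactly supported, does not depend on $\tau$, and is $e^{n^2}$ times a tame function.

The differential of $R$ has a right inverse of norm at most $n^C$ at every zero of $R$ in the support. Indeed, put $\Gamma=U_{(l)}^TU_{(l)}$, and let $(A,B)$ be a target. We seek $\dot V$ with $V^T\dot V=0$, and $\dot\zeta$ vanishing on $J$, such that
$$PX'\dot V+PU_{(l)}\dot\zeta^TV=A,\qquad\dot\zeta\Gamma-\dot V\Sigma=B .$$
Set $\dot V_J=-B_J\Sigma^{-1}$. Using the bound on the least singular value, choose the other rows of $\dot V$ so that
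$$X'\dot V=A-PU_{(l)}\Gamma^{-1}B^TV .$$
Then $V^T\dot V=\Sigma^{-1}U^TX'\dot V=0$. The matrix $\dot\zeta=(B+\dot V\Sigma)\Gamma^{-1}$ vanishes on $J$, and both equations hold.

By perturbation, such a right inverse exists wherever $|R|\le n^{-C_2}$, for a suitable $C_2$. On this set, $dR^T(dR\,dR^T)^{-1}$ defines tame vector fields that lift the coordinate derivatives of the target space. Insert a tame cutoff to this set. If $C_0$ is large, the error is at most $e^{-n^3}$.

Now use the heat equation for $g_\tau$, and integrate by parts $2N$ times along the lifted vector fields, where $N=n^3$. Since $g_\tau\le e^{Cn^2}$, we obtain
$$\Big|\frac{d^N}{d\tau^N}\int w_j\,g_\tau(R)\Big|\le e^{Cn^2}n^{CN},\qquad1/T\le\tau\le\tau_0,$$
with $C$ independent of $C_0$. For large $C_0$, the integral is therefore within $e^{-n^3}$ of its Taylor polynomial at $\tau_0$.

Averaging over the fixed variables and using (3.16), we obtain a polynomial $\pi(\tau)$ of degree at most $2n^3$, with coefficients in $L^1(\mathcal U)$, such that
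$$\|\rho_\tau(\cdot\,;0)-\pi(\tau)\|_{L^1(\mathcal U)}\le e^{-cn},\qquad1/T\le\tau\le\tau_0 .$$
In particular $\|\pi(\tau)\|_{L^1(\mathcal U)}\le2$ on this interval. Markov's inequality for polynomials, applied after pairing with a bounded function, gives $\|\pi'(\tau)\|_{L^1(\mathcal U)}\le Cn^6/\tau_0$. With $\tau_1=\tau_0n^{-7}$, it follows that $\|\pi(\tau)-\pi(\tau_1)\|_{L^1(\mathcal U)}\le C/n$ for $1/T\le\tau\le\tau_1$. This proves Proposition 2, and with it Theorem 1. $\square$

## 4. Proofs of Theorem 2 and Corollary 1

Let $\tau=e^{-cn}$ be as in Theorem 1. By Lemma 4(a), with probability $1-n^{-1/2+o(1)}$ the selected singular values are at least $1/n$ away from all others. Also $\|Z\|\le C\sqrt n$ with probability $1-e^{-cn}$. On these events, the Davis–Kahan theorem gives $|U(X)-U(X+\sqrt\tau Z)|\le n^C\sqrt\tau$ when the signs are matched. A maximal coupling of $U(X+\sqrt\tau Z)$ with $\mu$ proves part (a) of Theorem 2.

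For part (b), the law of large numbers shows that $X$ lies, with probability tending to one, in a fixed set of $\exp((h_0+o(1))pn)$ matrices. A ball of radius $e^{-rn}$ has $\mu$-measure $\exp(-(r+o(1))kpn)$. Since $rk>h_0$, the balls around the corresponding values of $U(X)$ have total measure $o(1)$.

In Corollary 1, the total variation distance between $X$ and $X+\sqrt\tau Z$ is at most
$$pn\,\mathrm E\int|f(x+\sqrt\tau Z_{11})-f(x)|\,dx=pn\cdot o(n^{-2}).$$
The corollary therefore follows from Theorem 1. $\square$

## Appendix

We use Theorems 2.8 and 2.10 of Bloemendal et al. (2014), which hold for independent standardized entries with uniformly bounded moments. For every $\epsilon>0$, outside an event of negligible probability, they give the following. All left and right singular vectors have entries at most $n^{-1/2+\epsilon}$ (*delocalization*). Also $|\#\{i:\sqrt n\sigma_i\ge x\}-\bar N(x)|\le n^\epsilon$ for all $x$, and the extreme eigenvalues of $S_n$ are within $o(1)$ of $(1\pm\sqrt y)^2$ (*rigidity*).

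**Lemma 4.** (a) *$\mathrm P(X\notin\Omega)$ is negligible, also if some signs are reversed. Uniformly in $i$ and $h>0$,*
$$\mathrm P(\sigma_i-\sigma_{i+1}\le h/\sqrt n)\le n^{o(1)}(h+n^{-1/2}).$$
*With probability $1-e^{-cn}$, $\|X\|\le K\sqrt n$, and a given set of $n-o(n)$ columns has least singular value at least $c\sqrt n$.*

(b) *Let $X\in\Omega^+$, and let each $\sigma_{i_a}$ be at least $d=n^{-1/2-\varepsilon}/4$ away from the other eigenvalues of $H$. Then $\sigma_{i_a}$, its spectral projection, $\mathcal J$ and $\Theta_a$ extend holomorphically to the complex ball $\{X+Y:|Y|_1\le n^{1/2-2\varepsilon}\}$. On this ball, the projection has entries $O(n^{-1+\varepsilon/2})$, $\mathcal J$ changes by a factor $1+o(1)$, and $\Theta_a$ changes by $o(1+\Theta_a)$. The value $\sigma_{i_a}$ moves by $o(d)$, and its distance to the other eigenvalues, capped at $4d$, decreases by at most $o(d)$.*

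**Proof.** (a) The first assertion follows from delocalization, rigidity and the spectral decomposition of $H$. The last is in Rudelson and Vershynin (2009).

For the gap, we use the interlacing argument of Nguyen, Tao and Vu (2017). Let $x$ be a column of $X$. Let $u$ be the $i$th eigenvector of $XX^T$, and let $(\lambda',u')$ be the $i$th eigenpair of $XX^T-xx^T$. Then
$$|x\cdot u|\,|x\cdot u'|=(\sigma_i^2-\lambda')|u\cdot u'|\le\sigma_i^2-\sigma_{i+1}^2 .$$
By delocalization, $|x\cdot u|\ge c$ for $n^{1-o(1)}$ columns. The vector $u'$ is delocalized and independent of $x$. So the Berry–Esseen theorem gives $\mathrm P(|x\cdot u'|\le Ch)\le Ch+n^{-1/2+o(1)}$. Markov's inequality for the number of such columns gives the claim.

(b) By the resolvent expansion, the resolvent bound in $\Omega$ holds on $\Omega^+$ up to a factor $2$. So the spectral measure of $H$ at a coordinate vector gives mass $O(n^{-1+\varepsilon/2})$ to each interval of length $n^{-1/2}$ in $[\sqrt n/K,\infty)$. At points near $\sigma_{i_a}$ whose distance from the spectrum is at least $cd$, the resolvent entries are therefore $O(n^{-1/2+3\varepsilon/2})$.

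At these points the Neumann series in $Y$ converges entrywise, with ratio $O(n^{-\varepsilon/2})$. Also $\log\det(H-z)$ changes by $o(1)$. The assertions on $\sigma_{i_a}$ and its projection follow by integrating over circles of radius comparable to $d$.

By the maximum principle, $\log(\det(H-z)/(z-\sigma_{i_a}))$ changes by $o(1)$ inside such a circle. Its second derivative at $\sigma_{i_a}$ is $-n^{1+2\varepsilon}\Theta_a$. Its exponential there is $\pm2\sigma_{i_a}^{n-p+1}\prod_{b\ne i_a}(\sigma_b^2-\sigma_{i_a}^2)$. This gives the assertions on $\Theta_a$ and $\mathcal J$. $\square$

With $Y$ as in (3.12), call $\omega$ a *$z$-frame* of $X$ if it is a frame of $X+Y(U,z)$.

**Lemma 5.** *There is a polynomial $\mathcal J(X,\omega,z)$ of degree $O(n)$, whose coefficients have absolute sum $e^{O(n\log n)}$, with the following properties. Here $d\omega=dU\,dV\,d\Sigma$ is Riemannian volume times a constant depending on $k$.*

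(a) *For $\tilde X=X+\sqrt\tau Z$ and measurable $h\ge0$,*
$$\mathrm E\sum_{z\text{-frames of }\tilde X,\ \mathcal J\ne0}h(\tilde X,\omega)=\int\mathrm E\big[h\,|\mathcal J|\,\delta(R(\tilde X+Y,\omega))\big]d\omega .$$

(b) *Every matrix has at most $n^{CL}$ $z$-frames with $\mathcal J\neq0$.*

(c) *At a selected frame with simple singular values, $\mathcal J(X,\omega,0)=\mathcal J(X)$.*

(d) *Let $X$ be a fixed matrix as in Lemma 4(b), and let $\tau=n^{-D}$ with $D$ large. The measure $\mathcal J(X)g_\tau(R(X,\omega))\,d\omega$ on $\{\max_a|\Sigma_{aa}-\sigma_{i_a}|\le d/2\}$ is within $n^C\sqrt\tau$, in total variation, of the law of the selected frame of $\tilde X$. The constant $C$ does not depend on $D$.*

**Proof.** Consider the square polynomial system
$$(X+Y)V=UM,\qquad(X+Y)^TU=V\Sigma,\qquad U^TU=V^TV=\mathrm{Id},$$
in the unknowns $U$, $V$, a diagonal matrix $\Sigma$ and a $k\times k$ matrix $M$. Its solutions have $M=\Sigma$. Let $\mathcal J$ be a constant multiple of its Jacobian determinant at $M=\Sigma$. At a $z$-frame, $|\mathcal J|$ is a constant multiple of the Jacobian of $\omega\mapsto R(X+Y,\omega)$. So (a) is the weighted Kac–Rice formula [Azaïs and Wschebor (2009), Chapter 6].

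For (b), add the unknowns $z_l^TV$ and $U_{(l)}^TU_{(l)}$, together with their defining equations. There are $N=(p+n)k$ unknowns in $(U,V)$, and $N'=O(L)$ other unknowns. With respect to these two groups, $N$ equations have bidegree at most $(1,1)$ and $N'$ have bidegree at most $(2,1)$. The multihomogeneous Bézout theorem [Morgan and Sommese (1987)] bounds the number of isolated solutions by the coefficient of $\alpha^N\beta^{N'}$ in $(\alpha+\beta)^N(2\alpha+\beta)^{N'}$. This coefficient is at most $2^{N'}\binom{N+N'}{N'}$.

For (c), use bases of singular vectors. The variations of the $a$th pair of vectors orthogonal to $U$ and $V$ give the factor $\sigma_{i_a}^{n-p}\prod_{b\notin\{i_1,\dots,i_k\}}|\sigma_b^2-\sigma_{i_a}^2|$. The rotations within the frame give $\prod_{a<a'}|\sigma_{i_a}^2-\sigma_{i_{a'}}^2|$. Because $k<p<n$, the pairs consisting of a matrix and a selected frame with simple selected singular values form a connected set. The sign of the determinant is therefore constant, and we choose it to be positive.

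For (d), condition on $R(\tilde X,\omega)=0$ in (a), so that $\tilde X=X-R(X,\omega)+\sqrt\tau(Z-\Pi Z)$. The region $|R|>n^2\sqrt\tau$ and the event $|Z|>n^2$ contribute at most $e^{-n^3}$. Otherwise $|\tilde X-X|\le2n^2\sqrt\tau$. Then $\omega$ is the selected frame of $\tilde X$, and $\mathcal J(\tilde X)=\mathcal J(X)(1+O(n^C\sqrt\tau))$. $\square$

The next proof uses the passage to a lazy random walk, which goes back to Kahn, Komlós and Szemerédi (1995). Inequality (A.1) in it is a simple variant of the negative correlation inequality of Campos et al. (2025).

**Lemma 6.** *Fix $\gamma'>0$. Let $U$ be $(\Lambda,T)$-regular, and let $(p+n)/2\le n'\le n$. For $t\in\mathbb R^{p\times k}$ put*
$$\mathcal I(t)=\int_{\mathbb R^k}\int_{\mathbb R^k}\exp\big(-|b|^2/2-|s|^2/T^2-\gamma'\|tb+Us\|_{\mathbb T}^2\big)\,ds\,db .$$

(a) *For all $x\in\mathbb R^p$, $\int\exp(-|s|^2/T^2-\gamma'\|x+Us\|_{\mathbb T}^2)\,ds\le C$.*

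(b) *$\int\mathcal I(t)^{n'}e^{-|t|^2/T^2}dt\le C^nn^{-pk/2}$.*

(c) *Let $X'$ be $p\times n'$, with independent entries satisfying (3.1). For every matrix $A$ and every fixed $C'$,*
$$\mathrm P\big(\|X'\|\le C'\sqrt n,\ |X'X'^TU-A|\le C'n/T\big)\le C^nT^{-pk}.$$

**Proof.** (a) The region where $|s|\ge T\sqrt\Lambda/2$ or $\|x+Us\|_{\mathbb T}\ge\sqrt\Lambda/2$ contributes at most $CT^ke^{-c\Lambda}\le Ce^{-c\Lambda/2}$. In the rest, regularity shows that two points with $\|x+Us\|_{\mathbb T}\le h$ are at most $4h$ apart.

(b) Let $\zeta\in\{0,\pm1\}^p$ have i.i.d. symmetric coordinates that are nonzero with a small constant probability. Then $\psi(x)=\mathrm Ee^{2\pi ix\cdot\zeta}$ lies between $e^{-\gamma'\|x\|_{\mathbb T}^2}$ and $e^{-c\|x\|_{\mathbb T}^2}$. Integrating in $b$ and $s$, we get
$$\mathcal I(t)\le\int e^{-2\pi^2|t^T\zeta|^2}\lambda(d\zeta),\qquad\lambda(d\zeta)=CT^ke^{-\pi^2T^2|U^T\zeta|^2}\,\mathrm P(d\zeta).$$
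By (a), $\lambda$ has mass at most $C$. We claim that every orthogonal projection $P$ of rank $j$ satisfies
$$\lambda(|P\zeta|^2\le cj)\le Ce^{-cj}.\tag{A.1}$$

The Hanson–Wright inequality gives $\mathrm Ee^{-|P\zeta|^2/2}\le Ce^{-cj}$. For $j\ge\Lambda/100$ this suffices, because $T\le e^{r_0\Lambda}$. For smaller $j$, let $g$ be standard normal and write
$$\int e^{-|P\zeta|^2/2}d\lambda=C\,\mathrm E\int e^{-|s|^2/T^2}\psi(Pg/2\pi+Us)\,ds .$$
By (a) and its proof, at a cost of $Ce^{-cj}$ we may assume that $|Pg|\le2\sqrt j$, $|s|\le T\sqrt\Lambda$ and $\|Pg/2\pi+Us\|_{\mathbb T}\le\sqrt j$. Regularity then forces $|s|\le4\sqrt j$. For each fixed $s$, $\mathrm E\psi(Pg/2\pi+Us)\le\mathrm Ee^{-|P\zeta|^2/2}$. This proves (A.1).

The integral in (b) is at most
$$C^n\int\det\Big(T^{-2}\mathrm{Id}+\sum_{i\le n'}\zeta_i\zeta_i^T\Big)^{-k/2}d\lambda^{\otimes n'}.$$
Examine the $\zeta_i$ in order. If the span of those already accepted has codimension $j'\ge1$, accept the next one when its squared distance from this span exceeds $cj'$. If the final codimension is $j$, the determinant is at least $c^pT^{-2j}p!/j!$. At least $n'-p\ge cn$ vectors are not accepted, so by (A.1) this case has measure at most $C^ne^{-cjn}$. Since $j!\le T^{5j}$, the total is at most $C^n(p!)^{-k/2}\sum_jT^{4kj}e^{-cjn}$. This proves (b).

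(c) Let $B=X'^TU+G/T$, where $G$ has i.i.d. $N(0,2)$ entries. On the event in question, with conditional probability at least $1/2$ we have $|B|^2\le Cn$ and $|X'B-A|\le Cn/T$. So its probability is at most
$$C^n\,\mathrm E\exp\big(-|B|^2/2-T^2|X'B-A|^2/4n\big).$$
Write the second Gaussian factor as a Fourier integral in $t$, and the conditional density of $B$ as a Fourier integral in $s$. The expectation over $X'$ becomes its characteristic function at $tB^T+Us^T$. We apply (3.1) and rescale $t$ and $s$ by $\Delta$. This changes $T$ by a bounded factor, which does not affect the proof of (b). The resulting bound is $C^n(n/T^2)^{pk/2}$ times the integral in (b). $\square$

The next lemma follows the net argument of Rudelson and Vershynin (2008). For single eigenvectors, results of this type are in Nguyen, Tao and Vu (2017) and Christoffersen et al. (2025).

**Lemma 7.** *Let $X$ have independent entries that satisfy (3.1), except possibly in one column. Consider only frames for which the diagonal entries of $\Sigma$ lie in $[\sqrt n/K,K\sqrt n]$. Each of the following holds on $\{\|X\|\le K\sqrt n\}$, outside an event of probability $e^{-n}$.*

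(a) *For fixed $D$, every frame with $\max|U_{ia}|\le n^{-1/2+\varepsilon/3}$ has $U$ and $V$ spread up to $n^D$.*

(b) *For fixed $|z|\le1$, every $z$-frame with $(\Lambda,T)$-regular $U$ has $V$ spread up to $T/n$.*

**Proof.** We begin with (b). Take a $1/T$-net of the regular matrices, consisting of regular matrices; it has at most $(CT)^{pk}$ points. Suppose that $V$ is not spread at $s$. Then $Vs=(X+Y)^TUs'$ with $s'=\Sigma^{-1}s$ and $cn^{-\varepsilon/2}\le|s'|\le CTn^{-3/2}$.

Replace $U$ by a net point $U_0$, $s'$ by a point $s_0$ of a $1/n$-net, and $\Sigma^2$ by a point $\Sigma_0^2$ of an $n/T$-net. Put $X_0=X+Y(U_0,z)$, a deterministic shift of $X$. Then
$$|X_0X_0^TU_0-U_0\Sigma_0^2|\le Cn/T,\tag{A.2}$$
and $\lfloor\varepsilon_1n\rfloor-1$ nonexceptional columns $x$ of $X_0$ satisfy $\|x\cdot U_0s_0\|_{\mathbb T}\le2n^{-\varepsilon}$. By Fejér's kernel, (3.1) and regularity, the last event has probability at most
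$$Cn^{-\varepsilon}\sum_{|l|\le n^\varepsilon}\exp(-c\min(l^2|s_0|^2,\Lambda))\le Cn^{-\varepsilon/2}$$
for each column. Given these columns and the exceptional one, (A.2) has probability at most $C^nT^{-pk}$, by Lemma 6(c). There are at most $2^nT^C\le C^n$ choices of the columns, $s_0$ and $\Sigma_0$. The union bound is thus $C^nn^{-cn}$.

For (a), suppose that $U$ is not spread up to $n^{D+2}$. Let $[S,2S]$ be the first dyadic range of $|s|$, starting from $n^{1/2-\varepsilon/2}$, in which the condition fails. Together with the bound on its entries, this makes $U$ $(\sqrt n,T)$-regular with $T=Sn^{-1/4}$. Take a maximal $1/T$-separated subset of all such $U$.

If $U'\in\mathbb R^{p\times k}$ is within $1/T$ of this subset, then for some $s$ in a fixed $1$-net of that range, at least $\varepsilon_1n/2$ coordinates of $U's$ are within $2n^{-\varepsilon}$ of an integer. For a matrix $U'$ with i.i.d. $N(0,1/n)$ entries, this has probability at most $n^C2^n(Cn^{-\varepsilon/2})^{\varepsilon_1n/2}$. By comparison of volumes, the subset has at most $C^nT^{pk}n^{-cn}$ points.

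Now (A.2) and Lemma 6(c) give probability at most $C^nn^{-cn}$ for each $S$. So $U$ is spread up to $n^{D+2}$, and hence $(\sqrt n,n^{D+1})$-regular. Part (b) then applies to $V$. $\square$

**Lemma 8.** *There is a function $q(X,\Sigma)=\sum_x\psi_x(\Sigma)q_x(X)$, with at most $n^C$ terms, that has the following properties.*

- *The $\psi_x$ are nonnegative and tame, have sum at most $1$, and are supported in $[\sqrt n/K,K\sqrt n]^k$.*
- *The $q_x$ are polynomials of degree at most $n^{1.05}$, whose coefficients have absolute sum at most $\exp(Cn^{1.05}\log n)$.*
- *If $\tilde X=X+\sqrt\tau Z$ with $0<\tau\le n^{-10}$, then $\mathrm E\sup_\Sigma q(\tilde X,\Sigma)^2\le C$. Moreover $\mathrm E\sum_{\text{frames of }\tilde X}q\operatorname{sgn}(\mathcal J)\delta_U$ is within $n^{-c}$ of the law of $U(\tilde X)$ in total variation.*

**Proof.** Put $\eta=n^{-\varepsilon}$. For an index $i$ and $x\asymp n$, we first construct an entire function $h_{i,x}(X)$ with three properties:

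1. It is at most $1$ in modulus for real $X$.
2. It is at most $\exp(n^{1/50}(\sqrt n\|X\|+n))$ in modulus for complex $X$.
3. It differs negligibly from $1_{\{\sqrt n\sigma_i\ge x\}}$ if $X$ is within $1/n$ of $\Omega$ and $|\sqrt n\sigma_i-x|\ge\eta$.

Let $f$ be the distribution function whose density is proportional to $(\sin(3u)/3u)^{2\lceil\log^2n\rceil}$. It is entire, with $|f(u)|\le Ce^{|u|\log^3n}$. On the real line outside $[-1,1]$, it is negligibly close to $1_{(0,\infty)}$. Put $w_l=n^{l/100}$ and $A_l=w_l\log n$. For $1\le l\le99$ define the centered smoothed counts
$$N_0=\operatorname{tr}f\Big(\frac{\sqrt nH-x}{\eta}\Big)-\bar N(x),\qquad N_l^\pm=\operatorname{tr}f\Big(\frac{\sqrt nH-x\pm2w_l}{w_l}\Big)-\bar N(x).$$
For every real $X$, all counts of level below $l$ lie in $[N_l^--1,N_l^++1]$. Within $1/n$ of $\Omega$, we have $|N_l^\pm|\le Cw_l$.

A step function on $[-1,1]$ with boundedly many jumps can be approximated to accuracy $e^{-M}$, outside windows of width $\beta$ around the jumps, by a $[0,1]$-valued polynomial of degree $O(M/\beta)$. We use this to choose polynomials $\phi_l$ of degree $d_l$ that take values in $[0,1]$ on $[-A_{l+1},A_{l+1}]$. On that interval we require the following.

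- The polynomial $\phi_0$ is negligibly close to $0$ below $i-\bar N(x)-2/3$, and to $1$ above $i-\bar N(x)-1/3$. Here $d_0=CA_1\log^2n$.
- For $l\ge1$, $\phi_l$ is within $\exp(-d_{l-1}\log^2n)$ of $1$ on $[-A_l/4,A_l/4]$, and of $0$ outside $(-A_l/2,A_l/2)$. Here $d_l=Cn^{1/100}d_{l-1}\log^2n$.

Put
$$h_{i,x}=\phi_0(N_0)\prod_{l=1}^{99}\phi_l(N_l^+)\phi_l(N_l^-).$$
Property 3 is immediate. Property 2 holds because $d_l=w_{l+1}n^{o(1)}$.

For property 1, suppose first that $|N_l^\pm|<A_l/2$ for all $l$. Then every factor lies in $[0,1]$. Otherwise, take the largest $l$ for which this fails. All factors of level at least $l$ lie in $[0,1]$, and one of them is at most $\exp(-d_{l-1}\log^2n)$. By Chebyshev's bound, the factors of lower level have product at most $\exp(Cd_{l-1}\log n)$ in modulus. This proves property 1.

Let $x=(x_1,\dots,x_k)$ run over a grid of mesh $\eta$. Take a tame partition of unity $\psi_x$ on a neighborhood of $[2\sqrt n/K,K\sqrt n/2]^k$, with $\psi_x$ supported where $|\sqrt n\Sigma_{aa}-x_a|\le\eta$ for all $a$. Let $q_x$ be the Taylor polynomial of degree $\lfloor n^{1.05}\rfloor$, at $X=0$, of
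$$\prod_{a=1}^kh_{i_a-1,\,x_a+3\eta}\,\big(1-h_{i_a+1,\,x_a-3\eta}\big),$$
where factors with index $0$ or $p+1$ are omitted.

Cauchy's estimate on the polydisc of radius $n^{-1/2}$ bounds the coefficients. Cauchy's estimate on the complex line through $X$ bounds the truncation error by
$$C\exp\big(-n^{1.05}+Cn^{1/50}(\sqrt n\|X\|+n)\big).$$
Since $\mathrm P(\|\tilde X\|>u)\le e^{-cu^2}$ for $u\ge C\sqrt n$, this error has second moment at most $e^{-n}$. The moment bound on $q$ follows.

Almost surely, $\tilde X$ has at most $p^k$ frames up to signs. We may thus discard the negligible event that $\tilde X$ is not within $1/n$ of $\Omega$. At a frame that is not selected, some $\Sigma_{aa}$ equals $\sigma_b$ with $b\ne i_a$. If $b<i_a$, then $\sqrt n\sigma_{i_a-1}\le x_a+\eta$, and the first factor with index $a$ is negligible. If $b>i_a$, the second is. At the selected frame, $\operatorname{sgn}\mathcal J=1$ and $q$ is bounded. It is negligibly close to $1$ when the adjacent gaps exceed $5\eta/\sqrt n$. By Lemma 4(a), this has probability at least $1-n^{-c}$. $\square$
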